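# Degrees $d\geqslant\sqrt{6n}+9$ in the Kobayashi Problem for Fano Schemes of Lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lines on a very general hypersurface $X\subset\mathbb P^n(\mathbb C)$ of degree $d\geqslant\sqrt{6n}$ form a variety $F_1(X)$ without rational curves. The conjectures of Lang and Demailly predict that entire curves disappear at about the same degree.

For large $n$ and for almost every $X$, we prove that $F_1(X)$ is Kobayashi-hyperbolic when:
$$d\geqslant\sqrt{6n}+9,$$
whereas it is never hyperbolic when:
$$d\leqslant\sqrt{6n}-2.$$
For the Fano schemes of $r$-planes, we likewise locate the threshold up to an additive constant depending only on $r$.

## 1. Introduction

For a hypersurface $X\subset\mathbb P^n(\mathbb C)$, let $F_r(X)$ be the Fano scheme of the $r$-planes contained in $X$. We determine, up to a bounded error, the degree from which it becomes hyperbolic. Throughout, *almost every* refers to Lebesgue measure on the space of equations.

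**Theorem 1.1.** *For all sufficiently large $n$, and for almost every hypersurface $X\subset\mathbb P^n$ of degree:*
$$d\geqslant\sqrt{6n}+9,$$
*the Fano scheme of lines $F_1(X)$ is Kobayashi-hyperbolic.*

This includes Fano hypersurfaces of index close to $n$. They are covered by lines, yet they carry no nonconstant family of lines parametrized by $\mathbb C$. When $d\leqslant\sqrt{6n}-2$ and $n\geqslant24$, every $X$ contains a plane, and the conclusion fails.

For general $r$, let $d_*(n,r)$ be the smallest $d$ such that:
$$\binom{d+r+1}{r+1}>(r+2)(n-r-1).$$

**Theorem 1.2.** *Let $r\geqslant1$, and let $n$ be large in terms of $r$.*

**(1)** *If $d\geqslant d_*(n,r)+(r+2)^2+2$, the equations of degree $d$ for which $F_r(X)$ is not Kobayashi-hyperbolic form a closed set of measure zero.*

**(2)** *If $d<d_*(n,r)$, then $F_r(X)$ is never hyperbolic.*

Part (2) follows at once from the classical existence of $(r+1)$-planes [DM]. Part (1) is the transcendental counterpart of two algebraic results. Riedl–Yang [RY] excluded rational curves from a very general $F_1(X)$ when $n\leqslant(d+1)(d+2)/6$. Bastianelli–Ciliberto–Flamini–Supino [BCFS] extended this to elliptic curves, to all $r$, and to complete intersections. The passage to entire curves is an instance of the conjectures in [La, De]. We know of no earlier result of this kind for Fano schemes of large dimension with $r\geqslant1$.

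For $r=0$ one has $F_0(X)=X$, and the question is Kobayashi's conjecture. Guo–Hou–Xie [GHX] recently proved it for almost every $X$ of degree $d\geqslant2n-2$, with $n$ large; their introduction gives the history of the subject. Our analytic strategy is theirs, as explained in Section 2.

Two questions remain open: the boundedly many degrees between (1) and (2), and the replacement of *almost every* by *Zariski-general*.

## 2. Preliminary: Link with the Work of Guo–Hou–Xie

Clemens [Cl] and Voisin [Vo] bound the genus of a curve by differentiating it with respect to the equation of $X$. Entire curves cannot be differentiated in this way. The remedy of [GHX] has three parts:

- replace entire curves by polynomial discs, with a dual tuple which prevents common zeros;
- use a degree bound to find variations of slow growth outside a bounded number of directions;
- form a determinant from these variations and from small auxiliary matrix directions.

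We use all three ideas, and we prove the versions that we need. The new points are a lower bound for the Hilbert function of every scroll in $X$ (Section 6), and its use to produce a multiplier of bounded degree. This multiplier lets a Hermitian metric replace the heights and currents of [GHX] (Section 7).

Set:
$$s:=r+1,\qquad k:=(r+2)^2+1,\qquad V:=\mathbb C^{n+1},\qquad V_j:=\operatorname{Sym}^jV^*.$$
Let $G$ be the Grassmannian of $s$-dimensional subspaces $S\subset V$, of dimension $N:=s(n-r)$. For $f\in V_d$, write $F_f:=\{S\in G: f|_S=0\}$. We assume throughout that $n$ is large, that $d>k$, and that:
$$\binom{d-k+s}{s}\geqslant(r+2)\,n.\tag{2.1}$$
Then $n+1\leqslant d^s$, so $d$ is large too. Note also that $(r+2)n\geqslant N+n+1$. We may suppose that $N>\binom{d+r}{r}$, since otherwise a general $F_f$ is finite or empty.

All norms are Hermitian and unitarily invariant, and $T_SG=\operatorname{Hom}(S,V/S)$ is identified with $\operatorname{Hom}(S,S^\perp)$. With $dd^c:=\frac i\pi\partial\bar\partial$, the Plücker vector $p$ defines the form $\omega:=dd^c\log|p|$ on $G$. The symbol $\oint$ denotes the mean over $|z|=1$.

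A large integer $H$ will tend to infinity. Constants $C$ never depend on $H$, and constants $C_r$ depend only on $r$. Put:
$$\kappa:=2^{-10},\qquad\beta:=\frac{\kappa}{8N},\qquad L:=5d+15,\qquad M:=\frac{8sL}{\kappa},\qquad D:=2LH.$$
For a polynomial map, $\|\cdot\|$ denotes the quadratic mean over $|z|=2$. The supremum over $|z|\leqslant3/2$ is at most $2\|\cdot\|$.

**Terminology 2.1.** Let $u:\mathbb C\to\operatorname{Hom}(\mathbb C^s,V)$ and $v:\mathbb C\to(\Lambda^sV)^*$ be polynomial maps of degree $\leqslant D$. Let $p$ be the wedge product of the columns of $u$. Call $(u,v)$ *$H$-admissible for $f$* if:
$$\|u\|<s,\qquad\|v\|<e^{4H},\qquad\|v(p)-1\|<\tfrac14,\qquad\|f\circ u\|<e^{-LH},$$
$$|p(0)\wedge p'(0)|>|p(0)|^2,\qquad\prod_{\zeta^M=1}|p(\zeta)|>e^{\kappa MH}|p(0)|^M.$$

The second and third conditions give $|p|\geqslant\frac14e^{-4H}$ for $|z|\leqslant3/2$. Hence the image of $u$ defines there a holomorphic map $\psi$ to $G$. The fifth condition says that $|\psi'(0)|>1$. Introduce the characteristic:
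$$T:=\oint\log|p|-\log|p(0)|=\int_{|z|<1}\log\frac1{|z|}\,\psi^*\omega.$$

The proof consists of four propositions.

**Proposition 2.2.** *If $F_f$ is not hyperbolic, then $f$ has an $H$-admissible pair for infinitely many $H$.*

**Proposition 2.3.** *There is an integer $J\leqslant C_r\,d^{s^2+s+1}\log d$ with the following property. Let $E\subset V_d$ be compact, and let $H$ be large. Assume that the $f\in E$ having an $H$-admissible pair form a set of measure $\geqslant H^{-2}$.*

*Then there exist $f\in E$, an $H$-admissible pair $(u,v)$ for $f$, a complex subspace $B\subset V_d$ of codimension $\leqslant J$, and polynomial matrices $\dot u_b$ depending $\mathbb C$-linearly on $b\in B$, such that for $|b|\leqslant1$:*
$$|\dot u_b|\leqslant e^H,\qquad|b\circ u+df(u)\,\dot u_b|\leqslant e^{H-LH}\qquad(|z|\leqslant1),\tag{2.2}$$
$$\oint|\theta_b|\leqslant e^{\beta H}.\tag{2.3}$$
*Here $\theta_b:=\dot u_bu^{-1}\bmod\psi$ is a holomorphic section of $\psi^*T_G$.*

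**Proposition 2.4.** *For $f$ outside a countable union of proper algebraic subsets of $V_d$, and for every subspace $\mathcal L\subset V_k$ of codimension $\leqslant Jd^s$, the set:*
$$\{S\in F_f:\ P|_S=0\ \text{ for all }P\in\mathcal L\}$$
*is finite.*

**Proposition 2.5.** *There is no sequence $H\to\infty$ of data as in the conclusion of Proposition 2.3 whose equations $f_H$ converge to an $f$ satisfying the conclusion of Proposition 2.4.*

They are proved in Sections 4, 5, 6 and 7 respectively. We first deduce the theorems from them.

## 3. End of Proof of Theorems 1.1 and 1.2

By Brody's lemma [Br], $F_f$ fails to be hyperbolic exactly when there is a holomorphic map $\varphi:\mathbb C\to F_f$ with $|\varphi'|\leqslant|\varphi'(0)|=1$. By Montel's theorem, such $f$ form a closed set.

Assume (2.1), and suppose that this set has positive measure. It then contains a compact set $E$ of positive measure which avoids the exceptional set of Proposition 2.4. Let $E_H$ be the relatively open subset of those $f\in E$ which have an $H$-admissible pair.

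By Proposition 2.2, every point of $E$ lies in infinitely many $E_H$. By the Borel–Cantelli lemma, $E_H$ has measure $\geqslant H^{-2}$ for infinitely many $H$. Apply Proposition 2.3 to these $H$, and extract a subsequence along which $f_H$ converges in $E$. This contradicts Proposition 2.5.

It remains to check (2.1). For $r=1$ one has $k=10$, and (2.1) reads $(d-8)(d-9)\geqslant6n$. This gives Theorem 1.1. For general $r$ and $d\geqslant d_*+k+1$, we have for large $n$:
$$\binom{d-k+s}{s}\geqslant\binom{d_*+s}{s}+\binom{d_*+s}{r}>(r+2)(n-s)+d_*\geqslant(r+2)n.$$
This gives Theorem 1.2 (1).

Lastly, if $d<d_*$ and $n$ is large, every hypersurface of degree $d$ contains a $\mathbb P^{r+1}$, by [DM, Théorème 2.1]. The hyperplanes of this $\mathbb P^{r+1}$ form a projective space inside $F_r(X)$, whence (2). ∎

## 4. From Entire Curves to Polynomial Frames

*Proof of Proposition 2.2.* Take $\varphi:\mathbb C\to F_f$ with $|\varphi'|\leqslant|\varphi'(0)|=1$, and set:
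$$t(z_0,R):=\int\log^+\frac R{|z-z_0|}\,\varphi^*\omega,\qquad t(R):=\sup_{z_0\in\mathbb C}t(z_0,R).$$
Then $t(R)\to\infty$ and $t(R)\leqslant CR^2$. Hence there are arbitrarily large $R$ with $t(16R)\leqslant2^9t(R)$. Fix one, and put $H:=\lceil t(16R)\rceil$.

Choose $z_0$ with $t(z_0,R)\geqslant t(R)-1$. Let $z_1$ be a point of the closed set $Z:=\{|\varphi'|\geqslant1/R\}$ nearest to $z_0$. The complement of $Z$ contributes at most $C$ to $t(z_0,R)$, and $|z-z_1|\leqslant2|z-z_0|$ on $Z$. Therefore:
$$t(z_1,2R)\geqslant t(R)-C\geqslant\kappa H+1.$$
Consider $\varphi_1(z):=\varphi(z_1+2Rz)$ on $|z|\leqslant4$. It satisfies $|\varphi_1'(0)|\geqslant2$.

A real-analytic positive definite matrix function on a circle can be written $g^*g$, with $g$ holomorphic and invertible on the closed disc (matrix spectral factorization, see [WM]). Apply this to the Gram matrix of any holomorphic frame of $\varphi_1$. We obtain a holomorphic frame $u$ which is orthonormal on $|z|=4$, and so has operator norm $\leqslant1$ inside.

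The function $-\log|p|$ is the Green potential of $\varphi_1^*\omega$ on this disc, hence it is at most $t(16R)$. Thus:
$$e^{-H}\leqslant|p|\leqslant1,\qquad\oint\log|p|-\log|p(0)|=t(z_1,2R).$$
By averaging, after a rotation of $z$:
$$\frac1M\sum_{\zeta^M=1}\log|p(\zeta)|-\log|p(0)|\geqslant\kappa H+1.$$

Next, put $\chi_i:=\bar p_i/|p|^2$. Let $w_{ij}$ be the Cauchy transform over $|z|<7/2$ of $\chi_i\,\partial\chi_j/\partial\bar z$. The functions:
$$v_i:=\chi_i+\sum_j(w_{ij}-w_{ji})\,p_j$$
are holomorphic. They satisfy $v(p)=1$, and $|v|\leqslant Ce^{3H}$ on $|z|\leqslant3$.

Now replace $u$ and $v$ by their Taylor polynomials of degree $D=2LH$. On $|z|\leqslant2$ the errors are at most $C2^{-D}$ and $Ce^{3H}(2/3)^D$. Before truncation we had $f\circ u=0$ and $|p|\geqslant e^{-H}$. So all six conditions hold when $H$ is large. ∎

**Lemma 4.1.** *Every $H$-admissible pair satisfies:*
$$T\geqslant\tfrac34\,\kappa H,\qquad\oint|\psi'|\leqslant CH.$$

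*Proof.* For $\alpha\in\mathbb C$ one has $\prod_\zeta|\zeta-\alpha|=|1-\alpha^M|\leqslant2\max(1,|\alpha|)^M$. So every nonzero scalar polynomial $q$ of degree $\leqslant sD$ satisfies:
$$\frac1M\sum_\zeta\log|q(\zeta)|\leqslant\oint\log|q|+\frac{sD}M\log2.$$
Apply this to $q=\ell(p)$, and average over unit linear forms $\ell$. The same inequality follows for $p$. Since $sD/M=\kappa H/4$, the sixth condition gives the first bound.

Let $\Pi:=u(u^*u)^{-1}u^*$ be the orthogonal projector onto $\psi$. On the unit circle, each real coordinate of $\Pi$ is bounded by $1$ and is a quotient of trigonometric polynomials of degree $\leqslant sD$. Unless constant, it takes each value at most $2sD$ times, so its total variation is at most $4sD$. This gives the second bound. ∎

## 5. Bézout Majorations and Variations of Slow Growth

The following argument is a quantitative Sard theorem in the spirit of [Yo].

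*Proof of Proposition 2.3.* Let $x$ be real coordinates of $f$, and let $y\in\mathbb R^m$ be real coordinates of $(u,v)$. Since $n+1\leqslant d^s$:
$$m\leqslant C_r\,d^{s^2+1}H.$$
After squaring, admissibility is expressed by six polynomial inequalities $\phi_i(x,y)>0$. They define an open set $\mathcal A$, bounded in $y$. The product $\Phi:=\prod\phi_i$ has degree $\Delta\leqslant C_rd$.

Choose an integer $J\leqslant C_rd^{s^2+s+1}\log d$, independent of $H$, such that:
$$\Delta^{m/J}\leqslant e^{\beta H/2}.$$
If $J>\dim_{\mathbb R}V_d$, take $B=0$. Assume from now on that this is not the case.

The function $\Phi$ is positive on each nonempty fibre $\mathcal A_x$ and vanishes on its boundary. Hence for small $c\in\mathbb R^m$ the equation $\nabla_y\Phi=c$ has a solution in $\mathcal A_x$. By the theorems of Sard and Fubini, almost every $c$ is a regular value of $\nabla_y\Phi(x,\cdot)$ for almost every $x$. We can therefore fix $c$ so that the projection of:
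$$\mathcal G:=\{(x,y)\in\mathcal A:\ \nabla_y\Phi=c,\ \det\nabla_y^2\Phi\neq0\}$$
covers a subset of $E$ of measure $\geqslant\frac12H^{-2}$. The set $\mathcal G$ is a manifold on which $x$ gives local coordinates. Let $\mathcal G_E$ be its part above $E$.

Consider the real coordinates of:
$$\Pi(z)\quad(|z|=1),\qquad u(z)\ \text{ and }\ e^{LH}(f\circ u)(z)\quad(|z|=\tfrac32).$$
Write them $Y_\sigma$, where $\sigma$ runs over a finite union $\mathcal Z$ of circles, equipped with angular measure. Each $Y_\sigma$ is bounded by $C$ on $\mathcal A$, and is a quotient of polynomials of degree $\leqslant\Delta$ in $(x,y)$, with nonvanishing denominator. View the $Y_\sigma$ as functions on $\mathcal G$, and set:
$$I:=\sum_{a_1<\dots<a_J}\int_{\mathcal Z^J}\left|\det\Big(\frac{\partial Y_{\sigma_i}}{\partial x_{a_j}}\Big)\right|d\sigma.$$

**Assertion 5.1.** *At some point of $\mathcal G_E$, one has $I\leqslant CH^2\Delta^m$.*

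*Proof.* Fix the $a_j$ and the $\sigma_i$. Consider the map whose components are the $Y_{\sigma_i}$ and the remaining coordinates of $x$. It sends $\mathcal G_E$ into a fixed box. The regular preimages of a point are nondegenerate solutions of $m+J$ equations of degree $\leqslant\Delta$ in $m+J$ unknowns. By Bézout's theorem there are at most $\Delta^{m+J}$ of them.

The area formula then gives $\int_{\mathcal G_E}I\,dx\leqslant C\Delta^m$, while $\mathcal G_E$ has measure $\geqslant\frac12H^{-2}$. ∎

Fix such a point, and define a seminorm on the real vector space $V_d$:
$$\mathsf N(b):=\int_{\mathcal Z}|dY_\sigma(b)|\,d\sigma.$$

**Assertion 5.2.** *On a real subspace $B_{\mathbb R}$ of codimension $<J$, one has $\mathsf N(b)\leqslant CI^{1/J}|b|$.*

*Proof.* By John's theorem there is a nonnegative quadratic form $Q$ with $\sqrt Q\leqslant\mathsf N\leqslant C\sqrt Q$, where $C$ depends only on $\dim V_d$. Let $\varrho^2$ be the $J$-th largest eigenvalue of $Q$. Then $\mathsf N\leqslant C\varrho|\cdot|$ on a subspace of codimension $J-1$, and $\mathsf N\geqslant\varrho|\cdot|$ on a subspace of dimension $J$.

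On the latter subspace, $\mathsf N$ is the support function of a zonoid which contains the ball of radius $\varrho$. If $(b_j)$ is an orthonormal basis of this subspace, the volume of the zonoid is [Sch, §5.3]:
$$\frac{2^J}{J!}\int_{\mathcal Z^J}|\det(dY_{\sigma_i}(b_j))|\,d\sigma.$$
By the Cauchy–Binet formula this is at most $CI$. Hence $\varrho^J\leqslant CI$. ∎

For large $H$, we get $\mathsf N(b)\leqslant e^{3\beta H/4}|b|$ on $B_{\mathbb R}$. Let $\partial_bu$ be the derivative of $u$ along $\mathcal G$ in the direction $b$.

The derivative of $f\circ u$ is $b\circ u+df(u)\,\partial_bu$. The derivative of $\Pi$ bounds the tangent vector $(\partial_bu)u^{-1}\bmod\psi$. So (2.2), by Cauchy's formula, and (2.3) hold for $\partial_bu$. To achieve complex linearity, take:
$$B:=B_{\mathbb R}\cap iB_{\mathbb R},\qquad\dot u_b:=\tfrac12(\partial_bu-i\,\partial_{ib}u).$$
The expressions estimated in (2.2) and (2.3) are $\mathbb C$-linear in $(b,\dot u)$, so the bounds persist. ∎

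## 6. Hilbert Functions of Scrolls

For an irreducible curve in $F_f$, let $\Sigma\subset\mathbb P^n$ be the $s$-dimensional variety swept out by its planes. Let $h(j)$ be the codimension in $V_j$ of the space $I_\Sigma(j)$ of forms vanishing on $\Sigma$.

**Proposition 6.1.** *For $f$ outside a countable union of proper algebraic subsets, every irreducible curve in $F_f$ satisfies:*
$$h(k)\geqslant\frac1{k!}\Big(\frac d{4s}\Big)^k.$$

This implies Proposition 2.4. Indeed, if the set considered there contained a curve, we would have $h(k)\leqslant Jd^s\leqslant C_rd^{k-1}\log d$, which is impossible for large $d$.

*Proof.* Suppose that the statement fails. Curves in $G$ form countably many algebraic families. Hence there is a variety étale over $V_d$, carrying a smooth family of connected projective curves with maps $\gamma_t:\Gamma_t\to F_{f_t}$ birational onto their images, for which $h(k)$ is constant and violates the bound.

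Fix a general member $\gamma:\Gamma\to F_f$, of genus $g$ and Plücker degree $e$. Take local frames $u_t$ of $\gamma_t$, and differentiate $f_t\circ u_t=0$ in the direction $b\in V_d$:
$$b\circ u+df(u)\,\dot u_b=0.\tag{6.1}$$

**Assertion 6.2.** *One has $2g-2>de$.*

*Proof.* This is the argument of [Cl, Vo]. Let $\mathcal N$ be the quotient of $\gamma^*T_G$ by the saturation of $T_\Gamma$. It is globally generated, of rank $N-1$ and of degree $\leqslant(n+1)e+2g-2$.

The $\dot u_b$ define a map $V_d\otimes\mathcal O_\Gamma\to\mathcal N$. Let $\mathcal N'$ be its image. By (6.1), $df$ maps $\mathcal N'$ onto $\operatorname{Sym}^dS^*$, which has rank $\binom{d+r}r$ and degree $\binom{d+r}se$. The kernel is the image of the bundle of forms vanishing on $S$, hence a quotient of $(V/S)^*\otimes V_{d-1}$. So the kernel becomes globally generated after a twist by $\mathcal O(1)$. Consequently:
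$$\deg\mathcal N\geqslant\deg\mathcal N'\geqslant\binom{d+r}se-\Big(N-1-\binom{d+r}r\Big)e.$$
By (2.1), this gives:
$$2g-2\geqslant\Big(\binom{d+s}s-N-n\Big)e\geqslant\binom{d+r}re>de.\qquad∎$$

Set $i:=\lfloor d/4k\rfloor$ and $\ell:=2ik\leqslant d/2$.

**Assertion 6.3.** *One has $h(\ell)\geqslant\dfrac{i^{s+1}}{2\,s!}\,h(k)$.*

*Proof.* By (2.1) and a count of dimensions, a general hypersurface contains no $\mathbb P^s$. So $\Sigma$ is not linear.

The map from the $\mathbb P^r$-bundle over $\Gamma$ to $\Sigma$ is birational. Otherwise, a general surface section of $\Sigma$ would carry an irreducible family of lines, with at least two through a general point. A general line would meet infinitely many lines of the family, hence all of them. The lines are not concurrent, so they would be coplanar, and $\Sigma$ would be linear. Thus $\deg\Sigma=e$.

Embed $\Sigma$ in $\mathbb P^{h(k)-1}$ by the forms of degree $k$. Its degree becomes $e_1:=k^se$, and its codimension is $q:=h(k)-1-s$. Since $h(k)\geqslant\binom{k+s}s\geqslant2s+2$, we have $q\geqslant h(k)/2$.

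Let $g_1$ be the geometric genus of a general curve section, and let $h_0$ be the Hilbert function of a general zero-dimensional section. Castelnuovo's inequalities [ACGH, Ch. III] state that:
$$h_0(j)\geqslant\min(e_1,\,jq+1),\qquad g_1\leqslant\sum_{j\geqslant1}\big(e_1-h_0(j)\big).$$
If $e_1\leqslant iq$, then $g_1\leqslant ie_1$. The normalized curve section covers $\Gamma$ with degree $k^r$, so $2g-2\leqslant2ike\leqslant de/2$. This contradicts Assertion 6.2.

Hence $h_0(j)\geqslant iq$ for all $j\geqslant i$. The first difference of a Hilbert function dominates the Hilbert function of a hyperplane section. Applying this $s$ times:
$$h(2ik)\geqslant\sum_{j=i}^{2i}\binom{2i-j+s-1}{s-1}h_0(j)\geqslant\binom{i+s}s\,iq.\qquad∎$$

For a general point $x$ of the cone over $\Sigma$, let $\rho$ be the dimension of:
$$T_x:=\{y\in V:\ dR(x)\,y=0\ \text{ for all }R\in I_\Sigma(k)\}.$$

**Assertion 6.4.** *One has $\rho>d/4s$.*

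*Proof.* Choose at most $n+1$ forms $R_a\in I_\Sigma(k)$ whose differentials cut out $T_x$ for general $x$. Since $h(k)$ is constant in the family, each $R_a$ extends to the nearby members. Differentiation gives forms $\dot R_{a,b}\in V_k$, linear in $b$, with:
$$\dot R_{a,b}\circ u+dR_a(u)\,\dot u_b=0.$$
The subspace $B_0$ of those $b$ for which all $\dot R_{a,b}$ vanish on $\Sigma$ satisfies:
$$\operatorname{codim}B_0\leqslant(n+1)\,h(k)\leqslant d^sh(k).$$

For a general plane $S$ of the curve, consider the linear maps $\xi:S\to V$ such that $dR_a(x)\,\xi(x)=0$ for all $a$ and all $x\in S$. Evaluation on a general basis of $S$ shows that they form a space of dimension $\leqslant s\rho$. For $b\in B_0$, the map $\dot u_bu^{-1}$ is one of them. So by (6.1), $B_0$ restricts to a subspace $K_S\subset\operatorname{Sym}^dS^*$ of dimension $\leqslant s\rho$.

Suppose that $s\rho\leqslant d/4$. Choose successively general planes $S_1,\dots,S_\nu$ of the curve and forms $P_j\in V_\ell$, such that $P_j$ vanishes on $S_1,\dots,S_{j-1}$ but not on $S_j$. Continuing as long as possible, we reach $\nu\binom{\ell+r}r\geqslant h(\ell)$.

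For each $j$, choose $U_j\subset V_{d-\ell}$ such that $P_jU_j$ injects into $\operatorname{Sym}^dS_j^*/K_{S_j}$, with:
$$\dim U_j\geqslant\binom{d-\ell+r}r-s\rho\geqslant\frac12\binom{\ell+r}r.$$
The sum of the $P_jU_j$ is direct and meets $B_0$ only in $0$: restrict an element of it to $S_j$, where $j$ is the first index with a nonzero component. Hence:
$$\tfrac12\,h(\ell)\leqslant\operatorname{codim}B_0\leqslant d^sh(k).$$
For large $d$, this contradicts Assertion 6.3. ∎

Finally, choose $\rho$ linear forms on $V$ which restrict to coordinates on $T_x$ for general $x$. No nonzero form of degree $\leqslant k$ in these variables vanishes on $\Sigma$. Indeed, one of minimal degree would have a nonzero differential at a general $x$. Multiplied by a power of a general linear form, it would give an element of $I_\Sigma(k)$ whose differential does not vanish on $T_x$. Therefore:
$$h(k)\geqslant\binom{\rho+k-1}k\geqslant\frac{\rho^k}{k!}>\frac1{k!}\Big(\frac d{4s}\Big)^k,$$
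contrary to our assumption. ∎

## 7. Final Minorations

We prove Proposition 2.5. Suppose that such a sequence exists. We pass to subsequences freely, and we usually omit the index $H$.

### The differentiated equation

At $S=\psi(z)$, with $|z|\leqslant1$, define the uniformly bounded map:
$$A:\operatorname{Hom}(S,S^\perp)\to\operatorname{Sym}^dS^*,\qquad(A\xi)(x):=df_H(x)\,\xi(x).$$
For large $H$, admissibility gives $|u^{-1}|\leqslant e^{5H}$, so the form $f_H|_S$ has norm $\leqslant Ce^{-15H}$.

For any matrix $\dot u$, the form $(df_H(u)\dot u)\circ u^{-1}$ differs from $A\big((1-\Pi)\dot uu^{-1}\big)$ by the derivative of $f_H|_S$ along $\Pi\dot uu^{-1}$. Take $\dot u=\dot u_b$ and $\dot u=u'$. By (2.2) and Cauchy's inequality, for $b\in B$ with $|b|\leqslant1$:
$$|\theta_b|\leqslant e^{6H},\qquad\big|A\theta_b+b|_S\big|\leqslant e^{-8H},\qquad|A\psi'|\leqslant e^{-8H}.\tag{7.1}$$

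### A Hermitian metric

Let $W\subset V^*$ have dimension $s+1$. Put:
$$U:=\operatorname{Sym}^{d-k}W,\qquad U':=\operatorname{Sym}^{d-k-1}W,\qquad\mathfrak g:=\operatorname{End}V.$$
By (2.1), the integer $a:=\dim U-(N-1)$ satisfies:
$$a\geqslant n+2.\tag{7.2}$$

On the space $\mathbb P(W)$ of lines $\mathbb C\lambda\subset W$, with its Fubini–Study form $\omega_0$, define the vector bundles:
$$\mathcal E_\lambda:=(\lambda U'\oplus\mathfrak g)^\perp\subset(U\oplus\mathfrak g)^*,$$
$$\mathcal J_\lambda:=\{\Omega\in\Lambda^{N-1}(U\oplus\mathfrak g)^*:\ \phi\wedge\Omega=0\ \text{ for all }\phi\in\mathcal E_\lambda\}.$$

**Lemma 7.1.** *There are a Hermitian metric $|\cdot|_*$ on the trivial bundle $\Lambda^{N-1}(U\oplus\mathfrak g)^*$ over $\mathbb P(W)$, and constants $\eta,C_1>0$, with the following property. For every holomorphic disc $\varpi$ in $\mathbb P(W)$, and every holomorphic section $\Omega\not\equiv0$ along it:*
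$$dd^c\log|\Omega|_*\geqslant\big(a-\tfrac14-C_1\mathbf 1_{\mathcal B}\big)\,\varpi^*\omega_0,$$
*where $\mathcal B$ is the set on which $\operatorname{dist}(\Omega,\mathcal J)>\eta|\Omega|$.*

*Proof.* The bundle $\mathcal E$ has rank $c':=\dim U-\dim U'\leqslant N-1$ and determinant $\mathcal O(-\dim U')$. Hence:
$$\mathcal J\cong\det\mathcal E\otimes\Lambda^{N-1-c'}\big((U'^*\otimes\mathcal O(1))\oplus\mathfrak g^*\big)$$
is a sum of line bundles of degree $\leqslant-a$. Give it a metric of curvature $\leqslant-a\,\omega_0$.

Choose a smooth complement to $\mathcal J$ and declare it orthogonal to $\mathcal J$. Give it a fixed metric multiplied by a large constant. As this constant grows, the norm of the second fundamental form of $\mathcal J$ tends to zero. By the Gauss formula, the curvature of the trivial bundle on unit vectors of $\mathcal J$ becomes $\leqslant-(a-\frac18)\omega_0$.

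Fix such a metric. By compactness, its curvature is $\leqslant-(a-\frac14)\omega_0$ on unit vectors near $\mathcal J$, and it is bounded on all unit vectors. Finally, $dd^c\log|\Omega|_*$ is at least minus the curvature in the direction of $\Omega$. ∎

By unitary invariance, $\eta$ and $C_1$ do not depend on $W$, and $|\cdot|_*$ is comparable to $|\cdot|$ uniformly in $W$.

### Choice of $W$

Contracting $p$ with a unit vector of $\Lambda^{s+1}W$ gives $\lambda_W(p)\in W$. Set $\delta_W(S):=|\lambda_W(p)|/|p|\leqslant1$. Where $\delta_W>0$, the restriction $W\to S^*$ is onto, with kernel $\mathbb C\lambda_W(p)$. The locus $\delta_W=0$ has codimension two in $G$.

Put $\omega_W:=dd^c\log|\lambda_W|$. The mean of $\log\delta_W$ over all $W$ is a finite constant, so the mean of $\omega_W$ is $\omega$. By invariance, the mean of $\mathbf 1_{\{0<\delta_W<\tau\}}\omega_W$ is $\varepsilon(\tau)\,\omega$, where $\varepsilon(\tau)\to0$ as $\tau\to0$. Fix $\tau$ with $3\varepsilon(\tau)\leqslant1/(8C_1)$.

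Let $\psi_W$ be the holomorphic disc $[\lambda_W(p)]$ in $\mathbb P(W)$. On the unit disc $\mathbb D$, consider the measures:
$$\mathsf m:=\log\frac1{|z|}\,\psi^*\omega,\qquad\mathsf m_W:=\log\frac1{|z|}\,\psi_W^*\omega_0.$$
The mean of $\mathsf m_W(\mathbb D)$ over $W$ is $T$. By Jensen's formula, the quantity $T-\log\delta_W(\psi(0))-\mathsf m_W(\mathbb D)$ is nonnegative, and its mean is a constant. So by Markov's inequality, for each $H$ we can choose $W$ such that:
$$\mathsf m_W(\mathbb D)\geqslant T-C,\qquad\mathsf m_W\{\delta_W\circ\psi<\tau\}\leqslant\frac T{8C_1}.\tag{7.3}$$
Where $\delta_W\geqslant\tau$, we have $\mathsf m_W\leqslant C_2\,\mathsf m$, with $C_2$ independent of $H$.

### Choice of a multiplier

We may assume that the probability measures $\psi_*\mathsf m/T$ converge to a measure $\mu$. Since $f_H|_S\to0$ uniformly along the discs, $\mu$ is supported on $F_f$.

**Assertion 7.2.** *The measure $\mu$ has no atoms.*

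*Proof.* Fix $S_0\in G$ and $t>1$. Pull back the Fubini–Study form by the linear map of the Plücker space which fixes the Plücker vector of $S_0$ and multiplies its orthogonal complement by $2t$. This gives a positive form $\omega+dd^c\chi$ on $G$, with $\chi$ smooth, which is $\geqslant t^2\omega$ near $S_0$.

By Jensen's formula, the integral of its pullback against $\log\frac1{|z|}$ is $T+O(1)$. As $T\to\infty$, we get $\mu\{S_0\}\leqslant t^{-2}$ for every $t$. ∎

The subspaces:
$$\mathcal L_H:=\{P\in V_k:\ P\cdot U\subset B\}$$
have codimension $\leqslant J\dim U\leqslant Jd^s$. We may assume that they converge to a subspace $\mathcal L$. By Proposition 2.4, the planes of $F_f$ on which all of $\mathcal L$ vanishes form a finite set, which is $\mu$-negligible. By Fubini's theorem, some $P\in\mathcal L$ satisfies $P|_S\neq0$ for $\mu$-almost every $S$.

Choose $P_H\in\mathcal L_H$ converging to $P$. For a small fixed $\tau'>0$, call $z\in\mathbb D$ *good* if, with $S=\psi(z)$:
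$$\delta_W(S)\geqslant\tau,\qquad\big|P_H|_S\big|\geqslant\tau',\qquad|\psi'(z)|\geqslant1.$$
Take $\tau'$ so small that, for large $H$, the second condition fails on a set of $\mathsf m$-measure $\leqslant T/(16C_1C_2)$. The third fails on a set of bounded $\mathsf m$-measure. Together with (7.3), this gives for large $H$:
$$\mathsf m_W\{z\text{ not good}\}\leqslant\frac T{4C_1}.\tag{7.4}$$

### The determinant

For $\alpha\in\mathfrak g$, let $\alpha_S\in T_SG$ be the induced tangent vector. Define the holomorphic surjection:
$$\Theta:U\oplus\mathfrak g\to\psi^*T_G,\qquad\Theta(w,\alpha):=\theta_{P_Hw}+H^{-1}\alpha_S,$$
and put:
$$\Omega_0:=\psi'\wedge\Lambda^{N-1}\Theta.$$
This is a section of $\Lambda^{N-1}(U\oplus\mathfrak g)^*\otimes\psi^*\det T_G$. Since $\det T_G=\mathcal O(n+1)$, the frame $p$ turns it into a holomorphic vector function $\Omega$ with:
$$|\Omega|=|\Omega_0|\,|p|^{n+1}.$$

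The components involving only $\mathfrak g$, together with $|\psi'(0)|>1$, give $|\Omega_0(0)|\geqslant C^{-1}H^{-N}$. On the unit circle we use Hadamard's inequality, the concavity of the logarithm, Lemma 4.1 and (2.3). They give $\oint\log|\Omega_0|\leqslant N\beta H+O(\log H)$. As $N\beta H\leqslant T/6$, we obtain the majoration:
$$\oint\log|\Omega|-\log|\Omega(0)|\leqslant\big(n+1+\tfrac16\big)T+O(\log H).\tag{7.5}$$

**Assertion 7.3.** *At every good point, $\operatorname{dist}(\Omega,\mathcal J_{\psi_W})\leqslant CH^{-1}|\Omega|$.*

*Proof.* Let $\phi$ be a unit vector of $\mathcal E_{\psi_W(z)}$. The restriction $U\to\operatorname{Sym}^{d-k}S^*$ is onto, with kernel $\lambda_WU'$, and multiplication by $P_H|_S$ is injective. So there is a linear form $\Lambda$ on $\operatorname{Sym}^dS^*$ such that:
$$\phi(w,\alpha)=-\Lambda\big((P_Hw)|_S\big).$$
By compactness, the first two conditions defining good points allow $|\Lambda|\leqslant C$. Consider the following linear form on $T_SG$:
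$$\xi\longmapsto\Lambda(A\xi)-\Lambda(A\psi')\,\frac{\langle\xi,\psi'\rangle}{|\psi'|^2}.$$
It vanishes on $\psi'$. Hence its composition $\phi_1$ with $\Theta$ satisfies $\phi_1\wedge\Omega=0$.

By (7.1) and $|\psi'|\geqslant1$, we have $|\phi_1-\phi|\leqslant C/H$. Thus $|\phi\wedge\Omega|\leqslant CH^{-1}|\Omega|$. Letting $\phi$ run through an orthonormal basis of $\mathcal E_{\psi_W(z)}$ gives the assertion. ∎

For large $H$, the set $\mathcal B$ of Lemma 7.1, applied with $\varpi=\psi_W$, therefore contains no good point. Integrate the inequality of that lemma against $\log\frac1{|z|}$. By Jensen's formula, (7.3) and (7.4):
$$\oint\log|\Omega|-\log|\Omega(0)|\geqslant\big(a-\tfrac14\big)T-\tfrac14T-C.$$
By (7.2), the right side is at least $(n+\frac32)T-C$. Comparison with (7.5) leaves:
$$\tfrac13\,T\leqslant O(\log H).$$
But $T\geqslant\frac34\kappa H$ by Lemma 4.1. This contradiction proves Proposition 2.5, and with it Theorems 1.1 and 1.2. ∎
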